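\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\StMod}{\operatorname{\mathsf{StMod}}}
\newcommand{\stmod}{\operatorname{\mathsf{stmod}}}
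\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\mcV}{\mathcal V}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfY}{\mathsf Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title[Dimension functions and $\pi$-points]{Dimension functions and $\pi$-points:\\ Growth of tensor powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a real valued, multiplicative dimension to each $\pi$-point of a finite group scheme, and prove that these and the ordinary dimension are the only dimension functions on its modules. They give a quantitative form of the classification of tensor ideals, by determining the exponential cost of building $N^{\otimes n}$ from $M^{\otimes n}$. In particular they compute the growth rate $\gamma(M)$ of the non-projective part of $M^{\otimes n}$. We deduce the conjecture of Benson and Symonds that $\gamma(M\otimes M^*)=\gamma(M)^2$, prove that $\gamma(M)$ is a cyclotomic integer, and find all its values below two.
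\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Carlson's rank varieties \cite{Ca}, and the $\pi$-points of Friedlander and Pevtsova \cite{FP1,FP2} that grew out of them, study a module over a finite group scheme $G$ by restricting it to copies of the algebra $K[t]/(t^p)$. The support of the module records which of these restrictions are not projective, and is a subset of $\Proj H^*(G,k)$. Two theorems account for much of its usefulness. The support of a tensor product is the intersection of the supports of the factors. And a finite dimensional module $N$ can be built from another one $M$, using tensor products, extensions and summands, precisely when the support of $N$ lies in that of $M$. The second theorem is due to Benson, Carlson and Rickard \cite{BCR} for finite groups. Benson, Iyengar, Krause and Pevtsova gave an approach to it, and to its counterpart for infinite dimensional modules, through $\pi$-points \cite{BIKP1}, and used this to treat all finite group schemes \cite{BIKP2}.

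Neither theorem says anything about size. One would like to know how much of a tensor product is non-projective, and how many copies of $M$ it takes to build $N$. Benson and Symonds \cite{BS} made the first question precise by introducing
\[
\gamma_G(M)=\lim_{n\to\infty}c(M^{\otimes n})^{1/n},
\]
where $c(X)$ is the dimension of what is left of $X$ when its projective summands are removed. For finite groups they proved that $\gamma_G$ is detected on elementary abelian subgroups and takes no value strictly between $1$ and $\sqrt2$. They conjectured that $\gamma_G(M\otimes M^*)=\gamma_G(M)^2$, and asked which numbers occur, in particular whether they are algebraic integers. These problems are pursued in Benson's memoir \cite{Be}. The difficulty is that there is usually no way to decompose $M^{\otimes n}$.

In this paper we answer both questions, up to subexponential factors, for every finite group scheme. The answer comes from replacing the support of a module by a function. For a $\pi$-point representing $\fp\in\Proj H^*(G,k)$, let $d_\fp(M)$ be the exponential growth rate of the number of its non-projective Jordan blocks on $M^{\otimes n}$. This number is non-zero exactly when $\fp$ is in the support of $M$, and one has
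\[
d_\fp(M\oplus N)=d_\fp(M)+d_\fp(N)\quad\text{and}\quad d_\fp(M\otimes N)=d_\fp(M)\,d_\fp(N).
\]
It is also subadditive on short exact sequences. Theorem~\ref{th:classification} says that, apart from the ordinary dimension, there are no other non-negative functions with these properties and value one on $k$. The values of $d_\fp$ lie in $\bbZ[2\cos(\pi/p^r)]$ for a suitable $r$, and are given by a finite formula; see Theorem~\ref{th:formula}.

Our main result, Theorem~\ref{th:main}, concerns the least cost $\beta(N,M)$ of building $N$ from $M$. For a non-projective module $N$ whose support lies in that of $M$, it asserts that
\[
\lim_{n\to\infty}\beta(N^{\otimes n},M^{\otimes n})^{1/n}
=\max\Bigl\{1,\ \max_{\fp\in\supp_G(M)}\frac{d_\fp(N)}{d_\fp(M)}\Bigr\}.
\]
Since $\beta(N,k)=c(N)$, a special case is the formula
\[
\gamma_G(M)=\max_\fp d_\fp(M).
\]
Thus the growth of the non-projective part is always seen at a single $\pi$-point. The conjecture of Benson and Symonds follows, as does the integrality of $\gamma_G(M)$. Its possible values below two are $0$, $1$ and the numbers $2\cos(\pi/p^j)$. We do not determine the subexponential factor in the growth of $c(M^{\otimes n})$.

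The proof has three steps. Although $\pi$-points do not respect tensor products, Section~\ref{se:pi} shows that they do so up to a bounded factor. In Section~\ref{se:additive} we move any $\pi$-point into a finite subgroup scheme of $\Ga\subset\SL_2$, in such a position that its Jordan blocks yield direct summands isomorphic to a Steinberg module. In Section~\ref{se:building} these summands are transported to an arbitrary point of $\Proj H^*(G,k)$, which makes a noetherian induction possible.

Several of the ideas have earlier sources. Restricting Steinberg modules to elementary abelian subgroups of $\SL_2$, so as to relate their representations to the higher Verlinde categories of \cite{BEO,Co}, is an idea of Coulembier and Flake \cite{CF1,CF2}. Their conjecture on the resulting tensor ideal is the subject of recent work of Sherman \cite{Sh}. For elementary abelian groups Sections~\ref{se:additive} and~\ref{se:values} are close to that work, although we use none of its results. Tensor products of almost split sequences were studied in \cite{AC,BC}. The passage between arbitrary points and closed points comes from \cite{BIKP2,BIKP3}, and strong generation of the local categories from \cite{BIKP4}. Finally, dimension functions are multiplicative versions of the rank functions of Chuang and Lazarev \cite{CL}, and their role here is modelled on Strassen's asymptotic spectrum of tensors \cite{St}.

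\section{$\pi$-points and Jordan blocks}
\label{se:pi}

Throughout, $G$ is a finite group scheme over a field $k$ of characteristic $p>0$. Modules are finite dimensional unless we say otherwise. We write $\stmod(kG)$ for their stable category, $\StMod(kG)$ for that of all modules, and $\Sigma=\Omega^{-1}$ for the suspension. For non-negative functions $f$ and $g$ of one or more modules, $f\asymp g$ means that $C^{-1}g\le f\le Cg$ for a constant $C$ that does not depend on the modules.

\subsection*{Support}
A \emph{$\pi$-point} of $G$ is a flat map of algebras $\alpha\colon K[t]/(t^p)\to KG_K$, with $K$ an extension field of $k$, that factors through the group algebra of a unipotent abelian subgroup scheme of $G_K$. We set $M_K=K\otimes_kM$. The following facts are from \cite{FP2}; see also \cite[\S2]{BIKP1}.

The radical of the kernel of restriction in cohomology along $\alpha$ is a point $\fp$ of $\Proj H^*(G,k)$, and we say that $\alpha$ \emph{represents} $\fp$. Every point is represented by a $\pi$-point over a finite extension of its residue field. Two $\pi$-points $\alpha$ and $\alpha'$, defined over $K$ and $K'$, represent the same point if and only if they are \emph{equivalent}: for every $kG$-module $M$, possibly infinite dimensional, $\alpha^*(M_K)$ is projective exactly when $\alpha'^*(M_{K'})$ is. The \emph{support} $\supp_G(M)$ consists of the points at which this restriction is not projective. For finite dimensional modules it agrees with cohomological support, and the sets that arise are the closed ones.

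\begin{theorem}[{\cite{BCR}, \cite[Theorem~10.3]{BIKP2}}]
\label{th:thick}
Every tensor ideal thick subcategory of $\stmod(kG)$ has the form $\{M\mid\supp_G(M)\subseteq\mcV\}$ for a unique specialisation closed subset $\mcV$ of $\Proj H^*(G,k)$.\qed
\end{theorem}

\subsection*{Counting Jordan blocks}
Let $\alpha$ be a $\pi$-point over $K$ and set $\theta=\alpha(t)$. We write $\rho_\alpha(M)$ for the number of Jordan blocks of $\theta$ on $M_K$ of size less than $p$. For every integer $i$ one has
\begin{equation}
\label{eq:rho}
\rho_\alpha(M)=\dim M-\rank\theta-\rank\theta^{p-1}=\dim_K\tExt^i_{K[t]/(t^p)}(K,\alpha^*M_K).
\end{equation}
So $\rho_\alpha$ is additive on direct sums, subadditive on short exact sequences, and unchanged by extending $K$.

\begin{lemma}
\label{le:equivalent}
If $\alpha$ and $\alpha'$ are equivalent $\pi$-points defined over $k$, then $\rho_\alpha\asymp\rho_{\alpha'}$.
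\end{lemma}

\begin{proof}
Let $L_\alpha$ be the $kG$-module induced from $k$ along $\alpha$. By adjunction, a possibly infinite dimensional module $M$ satisfies $\tExt^*_{kG}(L_\alpha,M)=0$ if and only if $\alpha^*M$ is projective. Thus the compact objects $L_\alpha$ and $L_{\alpha'}$ have the same right orthogonal in $\StMod(kG)$. They therefore generate the same localising subcategory, and hence the same thick subcategory \cite[Lemma~2.2]{Ne}.

Consider the modules $X$ for which there is a constant $C$ with $\dim\tExt^i_{kG}(X,M)\le C\rho_\alpha(M)$ for all $i$ and $M$. They form a thick subcategory, which contains $L_\alpha$ by \eqref{eq:rho}. So it contains $L_{\alpha'}$, and $\rho_{\alpha'}\le C\rho_\alpha$. The other inequality follows by symmetry.
\end{proof}

\begin{lemma}
\label{le:tensor}
For any $\pi$-point $\alpha$ one has $\rho_\alpha(M\otimes N)\asymp\rho_\alpha(M)\rho_\alpha(N)$.
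\end{lemma}

\begin{proof}
After extending the field and restricting, we may assume that $K=k$ and that $G$ is unipotent and abelian. Define $\pi$-points of $G\times G$ by
\[
\alpha'(t)=\theta\otimes1+1\otimes\theta\quad\text{and}\quad\alpha''(t)=\Delta(\theta),
\]
where $\Delta$ is the comultiplication; each is a composite of flat maps. Composing either of them with either projection $kG\otimes kG\to kG$ gives $\alpha$. By the K\"unneth formula they induce the same map on $H^*(G\times G,k)$, so they are equivalent, and Lemma~\ref{le:equivalent} applies.

View $M\otimes N$ as a module over $G\times G$. The value of $\rho_{\alpha''}$ on it is $\rho_\alpha(M\otimes N)$. Its restriction along $\alpha'$ is the sum of the tensor products of a Jordan block of $M$ and one of $N$. Such a product is projective if either block has size $p$. Otherwise its dimension is prime to $p$ and less than $p^2$, so it has between $1$ and $p^2$ non-projective blocks.
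\end{proof}

\subsection*{Dimension functions}

\begin{definition}
A \emph{dimension function} for $G$ assigns a real number $\delta(M)\ge0$ to each isomorphism class of $kG$-modules, in such a way that
\begin{enumerate}[\quad\rm(i)]
\item $\delta(M\oplus N)=\delta(M)+\delta(N)$;
\item $\delta(M\otimes N)=\delta(M)\delta(N)$ and $\delta(k)=1$;
\item $\delta(M)\le\delta(M')+\delta(M'')$ for each exact sequence $0\to M'\to M\to M''\to0$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{le:dimension}
For any $\pi$-point $\alpha$ the limit
\[
d_\alpha(M)=\lim_{n\to\infty}\rho_\alpha(M^{\otimes n})^{1/n}
\]
exists and is a dimension function. Moreover $d_\alpha\asymp\rho_\alpha$ and $d_\alpha(M)\le\dim M$.
\end{lemma}

\begin{proof}
Set $a_n=\rho_\alpha(M^{\otimes n})$ and let $C$ be the constant in Lemma~\ref{le:tensor}. The sequence $Ca_n$ is submultiplicative and the sequence $a_n/C$ is supermultiplicative. So the limit exists and lies between $a_1/C$ and $Ca_1$. It is at most $\dim M$, and (ii) follows from Lemma~\ref{le:tensor}. Hence
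\[
d_\alpha(M\oplus N)^n\asymp\sum_i\binom ni\rho_\alpha(M^{\otimes i}\otimes N^{\otimes(n-i)})\asymp\bigl(d_\alpha(M)+d_\alpha(N)\bigr)^n,
\]
with constants independent of $n$, and taking $n$th roots gives (i). For (iii), filter $M^{\otimes n}$ by tensor products of copies of $M'$ and $M''$ and argue in the same way, using the subadditivity of $\rho_\alpha$.
\end{proof}

The Klein four group already shows why a limit is needed.

\begin{example}
\label{ex:klein}
Let $p=2$, choose $\lambda\in k\setminus\{0,1\}$, and let $E$ be the additive subgroup of $k$ generated by $1$ and $\lambda$. Write $1+x$ and $1+y$ for these generators in $kE$. The group acts by translation on the space $V$ of polynomials of degree at most one. The element $\alpha(t)=\lambda x+y$ is zero on $V$ and has rank one on $V\otimes V$, so $\rho_\alpha(V)=2=\rho_\alpha(V\otimes V)$. Since $V^{\otimes3}\cong V\oplus V\oplus kE$, we get $\rho_\alpha(V^{\otimes n})=2^{\lceil n/2\rceil}$ and $d_\alpha(V)=\sqrt2$.
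\end{example}

\section{Subgroup schemes of the additive group}
\label{se:additive}

Let $Q$ be a subgroup scheme of $\Ga$ over $k$, of order $q=p^r$ with $r\ge1$, and set $m=q/p$. Write $k[\Ga]=k[z]$, and let $P_n$ be the space of polynomials of degree at most $n$, with $Q$ acting by translation.

The map $P_{q-1}\to k[Q]$ is an isomorphism of coalgebras and of $kQ$-modules. In particular $P_{q-1}$ is projective. The basis of $kQ$ dual to the monomials consists of elements $\partial^{(n)}$ for $0\le n<q$, which act on $P_{q-1}$ as the divided powers of $d/dz$. Therefore
\[
kQ=k[D_0,\dots,D_{r-1}]/(D_0^p,\dots,D_{r-1}^p)\quad\text{where $D_i=\partial^{(p^i)}$}.
\]
We call $t\mapsto D_{r-1}$ the \emph{standard $\pi$-point} of $Q\subset\Ga$, and write $\rho$ and $d$ for the functions it defines. Set
\[
S=P_{m-1},\qquad V=P_1,\qquad W=\bigoplus_{j=0}^{q-2}V^{\otimes j}.
\]
The module $S$ has dimension $m$, is generated by $z^{m-1}$, and is killed by $D_{r-1}$. So $S\cong kQ/(D_{r-1})$ is induced from $k$ along the standard $\pi$-point. It follows that
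\begin{equation}
\label{eq:S}
\Omega^2S\cong S\quad\text{and}\quad\dim\tExt^i_{kQ}(S,Y)=\rho(Y)\quad\text{for all $i$ and $Y$}.
\end{equation}

\subsection*{Splitting off summands}
Let $\iota\colon k\to V$ be the inclusion of the constants. The module $V$ is self-dual, and $\iota$ is dual to the map $V\to k$ that takes the coefficient of $z$.

\begin{lemma}
\label{le:almost-split}
A homomorphism $u\colon S\to Y$ of $kQ$-modules that is not a split monomorphism extends along $\iota\otimes S\colon S\to V\otimes S$.
\end{lemma}

\begin{proof}
Let $w\in\Ext^1_{kQ}(S,S)$ be the class of $0\to S\to V\otimes S\to S\to0$. We have to show that $u_*w=0$.

The ring $\End_{kQ}(S)=kQ/(D_{r-1})$ is local, and its radical is spanned by the $\partial^{(n)}$ with $0<n<m$. So an element $\phi$ of the radical lowers degrees, and $f\otimes g\mapsto f\cdot\phi(g)$ is a homomorphism $V\otimes S\to S$ extending it. Thus $\phi_*w=0$.

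As $kQ$ is a symmetric algebra, the Auslander--Reiten translate of $S$ is $\Omega^2S\cong S$. The Auslander--Reiten formula \cite[Chapter~IV]{ARS} gives a perfect pairing, natural in $Y$,
\[
\langle-,-\rangle\colon\Ext^1_{kQ}(S,Y)\times\sHom_{kQ}(Y,S)\lra k.
\]
For any $v\colon Y\to S$ the composite $vu$ is in the radical, and so
\[
\langle u_*w,v\rangle=\langle w,vu\rangle=\langle(vu)_*w,\id_S\rangle=0.\qedhere
\]
\end{proof}

For a $kQ$-module $Y$ set
\[
f(Y)=\dim\Coker\bigl(\iota^*\colon\Hom_{kQ}(V,Y)\lra\Hom_{kQ}(k,Y)\bigr).
\]
A map that factors through a projective module extends along $\iota$, so the same number is obtained with $\sHom$ in place of $\Hom$. The result below is used in both Section~\ref{se:values} and Section~\ref{se:building}.

\begin{theorem}
\label{th:summands}
For each $kQ$-module $Y$ one has $\rho(Y)\le f(S^*\otimes W\otimes Y)$, and $S^{\oplus\rho(Y)}$ is a direct summand of $W\otimes Y$.
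\end{theorem}

\begin{proof}
The $(q-1)$st tensor power of $V\to k$ is the multiplication map $V^{\otimes(q-1)}\to P_{q-1}$ followed by taking the coefficient of $z^{q-1}$. Dually, $\iota^{\otimes(q-1)}$ factors through a projective module. So the composite of the maps
\[
\sHom_{kQ}(V^{\otimes(q-1)}\otimes S,Y)\lra\cdots\lra\sHom_{kQ}(V\otimes S,Y)\lra\sHom_{kQ}(S,Y)
\]
induced by $\iota$ is zero. The last space has dimension $\rho(Y)$, which is therefore at most the sum of the dimensions of the cokernels of these maps. By adjunction and the self-duality of $V$, that sum is $f(S^*\otimes W\otimes Y)$.

For any module $X$, the maps $S\to X$ that are not split monomorphisms form a subspace whose codimension is the multiplicity of $S$ as a summand of $X$. By Lemma~\ref{le:almost-split} this multiplicity is at least $f(S^*\otimes X)$. Now take $X=W\otimes Y$.
\end{proof}

\subsection*{Standard $\pi$-points}
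A $\pi$-point of $G$ over $K$ is \emph{standard} if it is the standard $\pi$-point of a subgroup scheme $Q$ of $G_K$, for some embedding of $Q$ in $\Ga$.

\begin{lemma}
\label{le:standard}
When $k$ is algebraically closed, every closed point of $\Proj H^*(G,k)$ is represented by a standard $\pi$-point over $k$.
\end{lemma}

\begin{proof}
By \cite[Proposition~4.2]{FP1} the point is represented by a $\pi$-point over $k$ that factors through a subgroup scheme $\mathbb G_{a(n)}\times(\bbZ/p)^{n'}$, and such a group scheme embeds in $\Ga$. Choose a subgroup scheme $Q$ of $G$, of least order $p^r$, that embeds in $\Ga$ and whose group algebra contains an element $\theta$ defining a $\pi$-point that represents the given point.

Let $J$ be the radical of $kQ$. An element of $J$ defines a $\pi$-point if and only if it is not in $J^2$, and two such elements that are proportional modulo $J^2$ define equivalent $\pi$-points \cite[\S2]{FP1}. The dual of $J/J^2$ is the space $\Hom(Q,\Ga)$ of primitive elements of $k[Q]$. For any embedding in $\Ga$ it has basis $z,z^p,\dots,z^{p^{r-1}}$, dual to $D_0,\dots,D_{r-1}$.

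For each $i$ the map $\xi\mapsto\langle\xi^{p^i},\theta\rangle^{1/p^i}$ is a linear form on $\Hom(Q,\Ga)$. So there is a non-zero $\xi$ in this space with
\[
\langle\xi^{p^i},\theta\rangle=0\quad\text{for $0\le i\le r-2$}.
\]
Let $\Xi$ be the span of all the $\xi^{p^i}$ and let $s$ be its dimension. Then $\xi,\dots,\xi^{p^{s-1}}$ is a basis of $\Xi$.

Suppose that $s<r$, so that $\theta$ annihilates $\Xi$. Let $Q'$ be the kernel of $\xi$. Since $\xi$ embeds $Q/Q'$ in $\Ga$, the kernel of restriction $\Hom(Q,\Ga)\to\Hom(Q',\Ga)$ is $\Xi$. Dually, $\theta$ is congruent modulo $J^2$ to an element of the radical of $kQ'$. This contradicts the choice of $Q$.

Hence $s=r$. Then $\xi$ generates $k[Q]$, so it is an embedding of $Q$ in $\Ga$. With respect to this embedding $\theta$ is proportional to $D_{r-1}$ modulo $J^2$.
\end{proof}

\section{Frobenius--Perron dimensions}
\label{se:values}

We keep the notation of Section~\ref{se:additive} and compute $d$. As $d$ is unchanged by field extension, we assume in this section that $k$ is algebraically closed.

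Identify $\Ga$ with the subgroup of $\SL_2$ that fixes highest weight vectors. Then $P_n$ is the restriction of the dual Weyl module $\nabla(n)$. Write $\Delta(n)$ for the Weyl module and $T(n)$ for the indecomposable tilting module of highest weight $n$; see \cite[II.4 and II.E]{Ja}. The modules $V$, $S$ and $P_{q-1}$ are the restrictions of $T(1)$, $T(m-1)$ and $T(q-1)$; in particular $S\cong S^*$. Set
\[
[a]_n=\frac{\sin(a\pi/n)}{\sin(\pi/n)}.
\]

\begin{theorem}[{\cite{BEO}; see also \cite{Co}}]
\label{th:verlinde}
The quotient of the category of tilting modules for $\SL_2$ by the tensor ideal generated by $T(q-1)$ is a full monoidal subcategory of a finite tensor category $\Ver_q$. The indecomposable projective objects of $\Ver_q$ are the $T(i)$ with $m-1\le i\le q-2$. One has $\FP T(1)=2\cos(\pi/q)$, and the Frobenius--Perron dimension of each simple object has the form
\begin{equation}
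\label{eq:products}
[a_1]_p\,[a_2]_{p^2}\cdots[a_r]_{p^r}\quad\text{with $1\le a_1<p$ and $1\le a_2,\dots,a_r\le p$}.
\end{equation}
\end{theorem}

Since $P_{q-1}$ is projective, restriction to $Q$ is a monoidal functor from this quotient category to $\stmod(kQ)$. Let $w_i$ be the Frobenius--Perron dimension of the simple quotient of $T(i)$ in $\Ver_q$.

\begin{theorem}
\label{th:formula}
One has $d(V)=2\cos(\pi/q)$, and for every $kQ$-module $X$
\[
d(X)=\sum_{i=m-1}^{q-2}w_i\,f(T(i)\otimes X).
\]
In particular, $d(X)$ is a sum of numbers of the form \eqref{eq:products}.
\end{theorem}

\begin{proof}
Let $g(X)$ denote the right hand side; it is additive in $X$. The element $R=\sum w_i[T(i)]$ is the regular object of $\Ver_q$, and satisfies $[V]R=\FP(V)R$ by \cite[Proposition~6.1.11]{EGNO}. The same identity then holds in the real Green ring of $kQ$ modulo projectives. Since $d(S)>0$ we have $d(R)>0$, and so $d(V)=\FP(V)=2\cos(\pi/q)$. The identity also gives $g(V\otimes X)=d(V)g(X)$, and hence
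\begin{equation}
\label{eq:harmonic}
g(W\otimes X)=d(W)g(X).
\end{equation}

Being projective, $T(i)$ is a summand of $S^*\otimes S\otimes T(i)$ in $\Ver_q$, and so in $\stmod(kQ)$. By \eqref{eq:S} this yields $f(T(i)\otimes X)\le\rho(S\otimes T(i)\otimes X)$. So $g\le Cd$ for a constant $C$, by Lemma~\ref{le:dimension}.

\begin{claim}
The function $g$ is a scalar multiple of $d$.
\end{claim}

Let $\kappa$ be the supremum of $g(X)/d(X)$ over the modules with $d(X)>0$. The function $h=\kappa d-g$ is additive and non-negative. By \eqref{eq:harmonic} and Theorem~\ref{th:summands},
\[
d(W)h(X)=h(W\otimes X)\ge\rho(X)h(S).
\]
Now $h(X)/d(X)$ can be made arbitrarily small, whereas $\rho\asymp d$. So $h(S)=0$, that is, $\kappa=g(S)/d(S)$. The same argument applies to the infimum $\kappa'$ and the function $g-\kappa'd$. Thus $\kappa=\kappa'$, which proves the claim.\medskip

It remains to show that $g(k)=1$. It is not zero, since Theorem~\ref{th:summands} with $Y=k$ shows that $g(W)>0$. We shall check that
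\begin{equation}
\label{eq:invariants}
f(T)\le\dim\Hom_{\Ver_q}(k,T)\quad\text{for $T=T(i)$ with $i\le q-2$}.
\end{equation}
This suffices. Indeed, among the indecomposable projectives the right hand side is non-zero only for the injective envelope of the unit, where it is one. The simple quotient of that object is invertible \cite[\S6.4]{EGNO}, so its weight $w_i$ is one.

The module $T$ is filtered by modules $\nabla(j)=P_j$ with $j<q$. Each of these embeds in $k[Q]$, so has a one dimensional space of $Q$-invariants. The number of factors is $\sum_j\dim\Hom_{\SL_2}(\Delta(j),T)=\dim T^{\Ga}$. Therefore $T^Q=T^{\Ga}$, and this space is spanned by the images $u$ of highest weight vectors under maps $\Delta(j)\to T$.

If $j\ge1$, such a map extends to $V\otimes\Delta(j-1)$, because the quotient of this module by $\Delta(j)$ is a Weyl module or zero, and $T$ is tilting. Tensoring with a highest weight vector of $\Delta(j-1)$ then gives a $\Ga$-map $V\to T$ that extends $u$ along $\iota$. If $j=0$, then $u$ is an $\SL_2$-map $k\to T$. When it is zero in $\Ver_q$ it factors through a projective $kQ$-module, and again it extends. This proves \eqref{eq:invariants}.
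\end{proof}

\begin{example}
For $r=1$ the theorem says that a Jordan block of size $a$ has dimension $[a]_p$. For the group $E$ of Example~\ref{ex:klein} one has $S=V$ and $T(2)=V\otimes V$, and the formula reads
\[
d(X)=\sqrt2\,f(V\otimes X)+f(V\otimes V\otimes X).
\]
\end{example}

\section{Building one module from another}
\label{se:building}

We return to an arbitrary finite group scheme $G$ over an arbitrary field $k$ of characteristic $p$.

\begin{definition}
\label{de:cost}
A $kG$-module $N$ is \emph{built from} a list $X_1,\dots,X_s$ if, in $\stmod(kG)$, it is a direct summand of a module with a filtration whose factors are the $X_i$, in some order. The \emph{cost} $\beta(N,M)$ is the least value of $\sum_i\dim Z_i$ over all lists $M\otimes Z_1,\dots,M\otimes Z_s$ from which $N$ is built.
\end{definition}

\begin{remark}
\label{re:cost}
(1) Filtrations may be replaced by iterated extensions in the triangulated category $\stmod(kG)$. In particular, building is transitive: a member of a list may be replaced by any list from which it is built.

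(2) The cost $\beta(N,M)$ is finite exactly when $N$ is in the tensor ideal thick subcategory generated by $M$. By Theorem~\ref{th:thick} this means $\supp_G(N)\subseteq\supp_G(M)$. By the Krull--Schmidt theorem, $\beta(N,k)=c(N)$.

(3) The function $\beta(-,M)$ is subadditive on extensions and does not increase on passing to summands. One has $\beta(Z\otimes N,M)\le\dim Z\cdot\beta(N,M)$, and also
\[
\beta(Z\otimes N,Z\otimes M)\le\beta(N,M)\quad\text{and}\quad\beta(N,M')\le\beta(N,M)\beta(M,M').
\]
\end{remark}

\subsection*{Localisation}
For the rest of this section fix $\fp$ in $\Proj H^*(G,k)$, with closure $\mcV(\fp)$. Let $\sfT$ be the subcategory of $\stmod(kG)$ of modules with support in $\mcV(\fp)$, and $\sfY_\fp$ the subcategory of those with support in $\mcV(\fp)\setminus\{\fp\}$. Building \emph{modulo $\sfY_\fp$} means that finitely many modules in $\sfY_\fp$ may be added to the list.

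We use the localisation functor $Y\mapsto Y_\fp\cong k_\fp\otimes Y$ on $\StMod(kG)$ from \cite{BIK}. For finite dimensional $X$ and arbitrary $Y$ one has
\[
\tExt^*_{kG}(X_\fp,Y_\fp)\cong\tExt^*_{kG}(X,Y_\fp)\cong\tExt^*_{kG}(X,Y)_\fp,
\]
and $X_\fp=0$ if and only if $\fp\notin\supp_G(X)$.

\begin{lemma}
\label{le:lifting}
Let $X,X_1,\dots,X_s$ be in $\sfT$.
\begin{enumerate}[\quad\rm(i)]
\item If $X_\fp$ is a summand of an iterated extension of $(X_1)_\fp,\dots,(X_s)_\fp$, then $X$ is built from $X_1,\dots,X_s$ modulo $\sfY_\fp$.
\item For any summand $Z$ of such an extension, $Z\oplus\Sigma Z\cong B_\fp$ for some $B$ in $\sfT$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X'$ and $X''$ in $\sfT$, a morphism $X'_\fp\to X''_\fp$ has the form $\zeta^{-1}u_\fp$, with $u\colon X'\to\Sigma^nX''$ and $\zeta\in H^n(G,k)\setminus\fp$. The cone of $\zeta\colon X''\to\Sigma^nX''$ is in $\sfY_\fp$. This has two consequences. The cone of the given morphism is the localisation of a module in $\sfT$, namely the cone of $u$, that is built from $X''$ and $\Sigma X'$ modulo $\sfY_\fp$. And if the morphism is invertible then the cone of $u$ is in $\sfY_\fp$, so $X'$ is built from $X''$ modulo $\sfY_\fp$.

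By the first of these, the iterated extension is $X''_\fp$ for some $X''$ in $\sfT$ built from the $X_i$ modulo $\sfY_\fp$. In (i), a complement of $X_\fp$ is the cone of $X_\fp\to X''_\fp$, so has the form $X'_\fp$ with $X'$ in $\sfT$. By the second consequence, $X\oplus X'$ is built from $X''$ modulo $\sfY_\fp$. In (ii), the object $Z\oplus\Sigma Z$ is the cone of an idempotent endomorphism of $X''_\fp$.
\end{proof}

Let $L$ be the direct sum of the simple $kG$-modules and $\ell$ the Loewy length of $kG$. Call a possibly infinite dimensional $kG$-module $Y$ \emph{$\fp$-finite} if the homogeneous elements outside $\fp$ act invertibly on $\tExt^*_{kG}(L,Y)$, and this graded module has finite length $\lambda(Y)$ over $H^*(G,k)_\fp$. The first condition says that $Y\cong Y_\fp$. The $\fp$-finite modules are closed under cones. Using a composition series of a finite dimensional module $X$, one sees that
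\begin{equation}
\label{eq:length}
\operatorname{length}\tExt^*_{kG}(X,Y)\le\dim X\cdot\lambda(Y).
\end{equation}

Let $\Kos$ be the tensor product of the cones of the maps $k\to\Sigma^nk$ given by a finite set of homogeneous generators of $\fp$. Its support is $\mcV(\fp)$. If $Y$ is $\fp$-finite and non-zero, then so is $Y\otimes\Kos$, because an element of $\fp$ acts nilpotently on a module of finite length. Choose a homogeneous element outside $\fp$ of degree $e>0$ and set
\[
A_0=\bigoplus_{i=0}^{e-1}\Sigma^i(L\otimes\Kos)\quad\text{and}\quad F=(A_0)_\fp.
\]
Then $\Sigma F\cong F$, and $F$ is $\fp$-finite by the finite generation of cohomology \cite{FS}.

\begin{lemma}
\label{le:ghost}
There is a constant $C$ such that, for each $\fp$-finite module $Y$, the module $Y\otimes\Kos$ is a summand of an iterated extension of $\ell$ objects of the form $F^{\oplus a}$ with $a\le C\lambda(Y)$.
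\end{lemma}

\begin{proof}
Set $Z_0=Y\otimes\Kos$; by \eqref{eq:length} we have $\lambda(Z_0)\le\dim(L\otimes\Kos)\lambda(Y)$. Given a $\fp$-finite module $Z_i$, the module $\tExt^*_{kG}(F,Z_i)\cong\tExt^*_{kG}(A_0,Z_i)$ has a set of $a_i\le\dim A_0\cdot\lambda(Z_i)$ homogeneous generators. As $\Sigma F\cong F$, they yield an exact triangle
\[
F^{\oplus a_i}\lra Z_i\lra Z_{i+1}\lra\Sigma F^{\oplus a_i}
\]
in which $Z_i\to Z_{i+1}$ is zero on $\tExt^*_{kG}(F,-)$. Since $\lambda(Z_{i+1})\le\lambda(Z_i)+a_i\lambda(F)$, the numbers $a_0,\dots,a_{\ell-1}$ are bounded by a fixed multiple of $\lambda(Y)$.

Tensor the radical filtration of $Y$ with $\Kos$ and localise at $\fp$. This exhibits $Z_0$ as an iterated extension of $\ell$ objects, each a summand of a direct sum of copies of $F$. By the ghost lemma \cite[\S3]{Ch}, a composite of $\ell$ maps that vanish on $\tExt^*_{kG}(F,-)$ is zero when its source is such an extension. So $Z_0\to Z_\ell$ is zero, and $Z_0$ is a summand of its fibre. By the octahedral axiom that fibre is an iterated extension of the $F^{\oplus a_i}$ for $0\le i<\ell$.
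\end{proof}

\subsection*{Upper and lower bounds}
The next result says that near $\fp$, and after tensoring with fixed modules, any module $M$ behaves like a direct sum of $d_\alpha(M)$ copies of a fixed module.

\begin{theorem}
\label{th:local}
There are a standard $\pi$-point $\alpha$ representing $\fp$, modules $A$ and $B$ with support $\mcV(\fp)$, and a constant $C$, such that for every $kG$-module $M$ the following hold modulo $\sfY_\fp$.
\begin{enumerate}[\quad\rm(i)]
\item $B\otimes M$ is built from $\ell$ copies of $A^{\oplus a}$, for some $a\le Cd_\alpha(M)$.
\item $B^{\oplus\rho_\alpha(M)}$ is built from one copy of $A\otimes M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k(\fp)$ be the graded residue field at $\fp$, and $\bar K$ an algebraic closure of its degree zero part $k(\fp)_0$. The inclusion of $k(\fp)_0$ in $\bar K$ defines a closed point of $\Proj H^*(G_{\bar K},\bar K)$ over $\fp$. By Lemma~\ref{le:standard} this point is represented by a standard $\pi$-point. The subgroup scheme and its embedding in $\Ga$ are defined over a finite extension $K$ of $k(\fp)_0$ in $\bar K$. We obtain a subgroup scheme $Q$ of $G_K$ and a standard $\pi$-point $\alpha$ over $K$ that represents $\fp$. As a $\pi$-point of $G_K$ it represents a $K$-rational point $\fm$, and the map $k(\fp)_0\to k(\fm)_0=K$ is the given inclusion. Both graded fields have units of non-zero degree, so $k(\fm)$ is finite over $k(\fp)$.

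We use the notation of Section~\ref{se:additive} for $Q$. For a $KQ$-module $Z$ set
\[
I(Z)=\Hom_{KQ}(KG_K,S^*\otimes_KZ),
\]
viewed as a possibly infinite dimensional $kG$-module. The tensor identity \cite[I.3.6]{Ja} gives $I(Z)\otimes_kM\cong I(Z\otimes_KM_K)$.

\begin{claim}
The module $I(Z)$ is $\fp$-finite, and $\lambda(I(Z))$ is at most a fixed multiple of $d(Z)$. If $d(Z)>0$, then $I(Z)$ is non-zero in $\StMod(kG)$.
\end{claim}

Indeed, adjunction gives $H^*(G,k)$-linear isomorphisms
\[
\tExt^*_{kG}(L,I(Z))\cong\tExt^*_{KG_K}(L_K,I(Z))\cong\tExt^*_{KQ}(S,L_K^*\otimes_KZ).
\]
By \eqref{eq:S}, each graded piece has dimension $\rho(L_K^*\otimes_KZ)\asymp d(Z)$ over $K$; note that $k$ is a summand of $L$. If $\zeta$ is a homogeneous element of $H^*(G_K,K)$ outside $\fm$, then $\rho$ vanishes on its cone, and so on the tensor product of this cone with $L_K^*\otimes_KZ$. Hence $\zeta$ acts invertibly on the module above. Taking $\zeta$ of degree $e$, we see that its length over $H^*(G_K,K)_\fm$ is at most $e\rho(L_K^*\otimes_KZ)$. Its composition factors are shifts of $k(\fm)$, which is finite over $k(\fp)$. This proves the claim.\medskip

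Set $I'(Z)=I(Z)\oplus\Sigma I(Z)$. By the claim and Lemmas~\ref{le:ghost} and~\ref{le:lifting}(ii), there are modules $B$ and $A_1$ in $\sfT$ with
\[
B_\fp\cong I'(S)\otimes\Kos\quad\text{and}\quad(A_1)_\fp\cong I'(W)\otimes\Kos.
\]
Both objects are non-zero, so $B$ and $A=A_0\oplus A_1$ have support $\mcV(\fp)$.

We have $(B\otimes M)_\fp\cong I'(S\otimes_KM_K)\otimes\Kos$, so (i) follows from the claim and Lemmas~\ref{le:ghost} and~\ref{le:lifting}(i). By Theorem~\ref{th:summands}, the module $S^{\oplus\rho_\alpha(M)}$ is a summand of $W\otimes_KM_K$. Applying $I'(-)\otimes\Kos$ shows that $B_\fp^{\oplus\rho_\alpha(M)}$ is a summand of $(A_1\otimes M)_\fp$, and Lemma~\ref{le:lifting}(i) gives (ii).
\end{proof}

\section{Classification of dimension functions}
\label{se:classification}

\begin{theorem}
\label{th:classification}
Let $G$ be a finite group scheme over $k$. The function $d_\alpha$ depends only on the point $\fp$ that $\alpha$ represents; denote it $d_\fp$. For the maximal ideal $\fp$ of elements of positive degree set $d_\fp(M)=\dim M$. Then $\fp\mapsto d_\fp$ is a bijection from the set of homogeneous prime ideals of $H^*(G,k)$ to the set of dimension functions for $G$.
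\end{theorem}

\begin{proof}
Let $\delta$ be a dimension function. The module $kG\otimes M$ is free of rank $\dim M$. So if $\delta(kG)\ne0$, then $\delta(M)=\dim M$ for all $M$.

Suppose that $\delta(kG)=0$. Then $\delta$ is defined on $\stmod(kG)$, and the modules on which it vanishes form a proper tensor ideal thick subcategory. Let $\mcV$ be the corresponding subset in Theorem~\ref{th:thick}, and choose $\fp$ maximal in the complement of $\mcV$. Take $\alpha$, $A$, $B$ and $C$ from Theorem~\ref{th:local}. Then $\delta$ vanishes on $\sfY_\fp$ but not on $A$ or $B$, and that theorem gives
\[
\delta(B)\delta(M)\le\ell C\delta(A)d_\alpha(M)\quad\text{and}\quad\delta(B)\rho_\alpha(M)\le\delta(A)\delta(M).
\]
So $\delta\asymp d_\alpha$, by Lemma~\ref{le:dimension}. Both functions are multiplicative, so applying this to $M^{\otimes n}$ and taking $n$th roots gives $\delta=d_\alpha$.

Thus, having fixed $\alpha$ as in Theorem~\ref{th:local} for each $\fp$, the functions $d_\alpha$ and $\dim$ are all the dimension functions. For an arbitrary $\pi$-point $\alpha'$, the function $d_{\alpha'}$ vanishes on $M$ exactly when the point it represents is outside $\supp_G(M)$. Every closed set is a support, so $d_{\alpha'}$ determines that point. The remaining assertions follow.
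\end{proof}

\begin{corollary}
\label{co:properties}
Let $M$ be a $kG$-module and $\fp,\fq$ points of $\Proj H^*(G,k)$.
\begin{enumerate}[\quad\rm(i)]
\item $d_\fp(M^*)=d_\fp(M)$.
\item $d_\fp(M)$ is a sum of numbers of the form \eqref{eq:products}, for some $r$ with $p^r\le\dim kG$. It is either zero or at least one, and takes finitely many values as $\fp$ varies.
\item If $\fp\subseteq\fq$, then $d_\fp(M)\le d_\fq(M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The assignment $M\mapsto d_\fp(M^*)$ is a dimension function. It vanishes on the same modules as $d_\fp$, so the two are equal.

(ii) Represent $\fp$ by a standard $\pi$-point and apply Theorem~\ref{th:formula}. Only finitely many numbers \eqref{eq:products} are involved, each is at least one, and $d_\fp(M)\le\dim M$.

(iii) By \cite[Theorem~3.3]{CFP} there are a local domain $R$ over $k$ and a map of $R$-algebras $R[t]/(t^p)\to R\otimes_kkG$ whose generic and closed fibres are $\pi$-points representing $\fp$ and $\fq$. Ranks do not increase under specialisation, so the assertion follows from \eqref{eq:rho}, applied to the modules $M^{\otimes n}$.
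\end{proof}

\section{Growth of tensor powers}
\label{se:growth}

We can now prove the main result. It sharpens Theorem~\ref{th:thick}, which says only that the costs below are finite.

\begin{theorem}
\label{th:main}
Let $G$ be a finite group scheme over $k$, and let $M$ and $N$ be $kG$-modules with $N$ not projective and $\supp_G(N)\subseteq\supp_G(M)$. Then
\[
\lim_{n\to\infty}\beta(N^{\otimes n},M^{\otimes n})^{1/n}
=\max\Bigl\{1,\ \max_{\fp\in\supp_G(M)}\frac{d_\fp(N)}{d_\fp(M)}\Bigr\}.
\]
\end{theorem}

\begin{proof}
Let $\sigma$ be the right hand side; the maximum exists by Corollary~\ref{co:properties}(ii). Since $d_\fp(Z)\le\dim Z$, the definition of the cost gives
\[
d_\fp(N)^n\le\beta(N^{\otimes n},M^{\otimes n})\,d_\fp(M)^n.
\]
The cost is also at least one, as $N^{\otimes n}$ is not projective. So it is at least $\sigma^n$.

For the upper bound fix $\tau>\sigma$, and let $\sfC$ consist of the modules $X$ with
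\[
\beta(X\otimes N^{\otimes n},M^{\otimes n})=O(\tau^n)\quad\text{as $n\to\infty$}.
\]
By Remark~\ref{re:cost} this is a tensor ideal thick subcategory, and it suffices to show that it contains $k$. Suppose it does not, and choose $\fp$ maximal outside the subset that corresponds to $\sfC$ in Theorem~\ref{th:thick}. Take $\alpha$, $A$ and $B$ from Theorem~\ref{th:local}. Then $\sfY_\fp\subseteq\sfC$, and $B$ is not in $\sfC$.

\begin{claim}
There is a constant $C'$ such that, for each $j\ge1$, the module $B\otimes N^{\otimes j}$ is built modulo $\sfY_\fp$ from modules $B\otimes M^{\otimes j}\otimes Z_i$ with $\sum_i\dim Z_i\le C'\sigma^j$.
\end{claim}

If $d_\fp(N)=0$, then $B\otimes N^{\otimes j}$ is in $\sfY_\fp$ and there is nothing to prove. Otherwise $d_\fp(M)>0$, and we proceed in four steps, all modulo $\sfY_\fp$. Set $b=\beta(A,B)$, which is finite.

First, by Theorem~\ref{th:local}(i) the module $B\otimes N^{\otimes j}$ is built from $\ell$ copies of $A^{\oplus a}$, where $a$ is at most a fixed multiple of $d_\fp(N)^j\le\sigma^jd_\fp(M^{\otimes j})$. By Lemma~\ref{le:dimension} we thus have $a\le C_1\sigma^j\rho_\alpha(M^{\otimes j})$, with $C_1$ independent of $j$. Next, $A^{\oplus a}$ is built from $B^{\oplus a}$ at cost at most $b$. By Theorem~\ref{th:local}(ii), the module $B^{\oplus a}$ is built from $\lceil C_1\sigma^j\rceil$ copies of $A\otimes M^{\otimes j}$. Finally $A\otimes M^{\otimes j}$ is built from $B\otimes M^{\otimes j}$ at cost at most $b$. The total is at most $\ell b^2\lceil C_1\sigma^j\rceil$, and the claim follows because $\sigma\ge1$.\medskip

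Now fix $j$ with $C'\sigma^j<\tau^j$, and let $Y_1,\dots,Y_s$ be the modules in $\sfY_\fp$ that the claim requires for this $j$. Set $u_n=\beta(B\otimes N^{\otimes n},M^{\otimes n})$, which is finite. Tensoring the claim with $N^{\otimes n}$ and using Remark~\ref{re:cost}(3), we get for $n\ge1$
\[
u_{n+j}\le C'\sigma^ju_n+\sum_{i=1}^s\beta(Y_i\otimes N^{\otimes n},M^{\otimes n})\,\beta(M^{\otimes n},M^{\otimes(n+j)}).
\]
The last factor is at most $\beta(M,M^{\otimes(j+1)})$, which is finite, and each $Y_i$ is in $\sfC$. So $u_{n+j}\le C'\sigma^ju_n+O(\tau^n)$. Since $C'\sigma^j<\tau^j$, it follows that $u_n=O(\tau^n)$. Thus $B$ is in $\sfC$, a contradiction.
\end{proof}

\subsection*{The invariant of Benson and Symonds}
In what follows we assume that $kG$ is not semisimple, so that $G$ has $\pi$-points.

\begin{corollary}
\label{co:gamma}
For every $kG$-module $M$ there is an equality
\[
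\gamma_G(M)=\max\{d_\fp(M)\mid\fp\in\Proj H^*(G,k)\},
\]
and the maximum is attained at a closed point.
\end{corollary}

\begin{proof}
Both sides are zero when $M$ is projective. Otherwise apply Theorem~\ref{th:main} to the costs $\beta(M^{\otimes n},k)=c(M^{\otimes n})$, and use parts (ii) and (iii) of Corollary~\ref{co:properties}.
\end{proof}

For finite groups, the first equality below is the conjecture from \cite{BS}.

\begin{corollary}
For all $kG$-modules $M$ and $N$ one has
\[
\gamma_G(M\otimes M^*)=\gamma_G(M)^2,\qquad\gamma_G(M\oplus M^*)=2\gamma_G(M),
\]
and $\gamma_G(\Hom_k(M,N))=\gamma_G(M\otimes N)$.
\end{corollary}

\begin{proof}
Combine Corollary~\ref{co:gamma} with Corollary~\ref{co:properties}(i).
\end{proof}

\begin{corollary}
The number $\gamma_G(M)$ is a sum of products of the form \eqref{eq:products}, so it is an algebraic integer in $\bbZ[2\cos(\pi/p^r)]$ for some $r$ with $p^r\le\dim kG$. If $\gamma_G(M)<2$, then it is $0$, $1$ or $2\cos(\pi/p^j)$ for some $j\ge1$.
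\end{corollary}

\begin{proof}
The first assertion follows from Corollaries~\ref{co:gamma} and~\ref{co:properties}(ii), since $[a]_{p^j}$ is an integer polynomial in $2\cos(\pi/p^r)$ for $j\le r$.

For $1\le a<n$, the number $[a]_n$ is $1$ when $a\in\{1,n-1\}$, is $2\cos(\pi/n)$ when $a\in\{2,n-2\}$, and is at least $2$ otherwise. In particular it is either $1$ or at least $\sqrt2$. So a non-zero value below two is a single product, with at most one factor different from $1$.
\end{proof}

All these values occur, as the following version of an example from \cite{BS} shows.

\begin{example}
Let $E$ be an additive subgroup of $k$ of order $q=p^j$, acting on $V=P_1$. By Theorem~\ref{th:verlinde}, the module $V^{\otimes n}$ is the sum of a projective module and at most $(2\cos(\pi/q))^n$ modules $T(i)$ with $i\le q-2$. Together with Theorem~\ref{th:formula} this gives $\gamma_E(V)=2\cos(\pi/q)$.

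For the Klein four group of Example~\ref{ex:klein}, the modules $V$ and $V\otimes V$ are supported at the same single point, so support does not distinguish them. Their dimensions at that point are $\sqrt2$ and $2$. The cost of building $(V\otimes V)^{\otimes n}$ from $V^{\otimes n}$ therefore has exponential growth rate $\sqrt2$, while the cost in the other direction is subexponential.
\end{example}

\end{document}
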